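\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsfonts, amssymb, amsmath, enumerate, hyperref}

\numberwithin{equation}{section}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\def \C {\mathbb{C}}
\def \R {\mathbb{R}}
\def \FF {\mathcal{F}}
\def \KK {\mathcal{K}}
\def \e {\varepsilon}
\def \HS {\mathrm{HS}}
\def \free {\mathrm{free}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Delocalization of invariant subspaces]
{Delocalization of invariant subspaces of non-Hermitian random matrices}
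\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20}

\begin{document}

\begin{abstract}
  We show that complete delocalization extends from the eigenvectors of a non-Hermitian
  random matrix to its invariant subspaces.
  Let $A$ be an $n \times n$ matrix with i.i.d.\ centered sub-gaussian entries of variance $1/n$.
  If the entries have a sufficiently regular density, then with high probability every unit vector
  in every $k$-dimensional invariant subspace has coordinates of order at most $\sqrt{k/n}$,
  up to a logarithmic factor.
  For arbitrary entries, including random signs, we prove the bound $O(\sqrt{k \log n/n})$
  for all invariant subspaces whose spectrum does not connect the origin to the unit circle,
  and in particular throughout the bulk.
  The proofs rest on concentration inequalities that hold uniformly over rational functions
  of a random matrix.
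\end{abstract}

\maketitle

\section{Introduction}
%-------------

The subject of this paper is the delocalization of invariant subspaces of a non-Hermitian random matrix.
A subspace $E \subseteq \C^n$ of dimension $k$ always contains a unit vector with a coordinate of size
at least $\sqrt{k/n}$, because $\sum_i \|P_E e_i\|_2^2 = k$. Let us call $E$ completely delocalized
if no unit vector in $E$ exceeds this level by more than a logarithmic factor.
The complex Ginibre matrix provides the model case. It has $\binom{n}{k}$ invariant subspaces
of dimension $k$, each uniformly distributed in the Grassmannian. A union bound gives
$\|v\|_\infty = O(\sqrt{k \log n/n})$ for all unit vectors in all of them.

Beyond the Gaussian case, much is known about individual eigenvectors.
For Wigner matrices, complete delocalization is due to Erd\H{o}s, Schlein and Yau \cite{ESY};
see \cite{BL} for the sharp bounds.
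For non-Hermitian matrices with independent entries, Rudelson and Vershynin \cite{RV deloc}
obtained the bound $O(n^{-1/2} \log^{9/2} n)$. Bounds of order $n^{-1/2+o(1)}$ also follow from local
laws \cite{AEK1, AEK2}, and Cipolloni and Landon \cite{CL} reached the optimal order $\sqrt{\log n/n}$
for i.i.d.\ entries. Lower bounds on the coordinates were studied in \cite{RV nogaps, LO, LT}.
For a bounded number of eigenvectors with well separated eigenvalues,
joint asymptotic normality was proved in \cite{DYYY}.

In the Hermitian case, bounds on eigenvectors pass to invariant subspaces at once, by orthogonality.
In the non-Hermitian case they do not. A linear combination of delocalized vectors can be localized,
and the obvious estimate loses the inverse of the smallest singular value of the system of $k$ unit
eigenvectors. This loss is unbounded already for $k=2$, since close eigenvalues have almost parallel
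eigenvectors; see \cite{BZ}. There are also $\binom{n}{k}$ subspaces to consider, which is too many
for estimates that fail with polynomially small probability.
As far as we know, it has been open whether the invariant subspaces of any non-Gaussian
i.i.d.\ ensemble are completely delocalized.

\medskip

We answer this question for all invariant subspaces when the entries have a regular density,
and for all invariant subspaces in the bulk when the entries are arbitrary sub-gaussian variables.
No information about eigenvalue gaps or about the conditioning of the eigenvectors is needed.

Throughout the paper $n \ge 2$, and
$$
A = n^{-1/2} (\xi_{ij})_{i,j \le n},
$$
where $\xi_{ij}$ are independent copies of a sub-gaussian random variable $\xi$ with
$\E \xi = 0$ and $\E |\xi|^2 = 1$. We assume that $\xi$ is either real, or complex with independent
real and imaginary parts.

We call a real variable $\xi$ {\em smooth} if it has an absolutely continuous density $f$ whose
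score $f'(\xi)/f(\xi)$ is sub-gaussian. This holds, for instance, if $f = e^{-V}$ with
$|V'(t)| \le C(1+|t|)$. A complex variable is smooth if its real and imaginary parts are.
We say that $\xi$ has a {\em Gaussian component} if it is distributed as $\zeta + \sigma\gamma$,
where $\sigma>0$ and $\gamma$ is a standard Gaussian variable independent of $\zeta$.
Here $\gamma$ is real or complex according to whether $\xi$ is.

\begin{theorem}[Delocalization, smooth entries]		\label{thm: smooth}
  Let $\xi$ be smooth, and let $D>0$. With probability at least $1-n^{-D}$,
  every invariant subspace $E$ of $A$ satisfies
  $$
  \|v\|_\infty \le C \log^{3/2} n \, \sqrt{\frac{\dim E}{n}} \, \|v\|_2
  \quad \text{for all } v \in E.
  $$
  If $\xi$ has a Gaussian component, the same holds with $\log^{1/2} n$ in place of $\log^{3/2} n$.
  The constant $C$ is determined by $D$ and the law of $\xi$.
\end{theorem}

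\begin{remark}[Optimality]
  The factor $\sqrt{\dim E/n}$ cannot be improved for any subspace.
  The Ginibre matrix shows that the factor $\log^{1/2} n$ is needed when $\dim E = 1$.
\end{remark}

\begin{remark}[Schur vectors]
  Equivalently, in every Schur decomposition $A = UTU^*$, whatever the order of the eigenvalues,
  one has $\sum_{j \le k} |U_{ij}|^2 \le C (k/n) \log^3 n$ for all $i$ and $k$.
\end{remark}

For entries without a density we need a condition on the spectrum of the subspace.
Recall that the eigenvalues of $A$ fill the unit disc. A {\em $\delta$-crossing} is a finite
sequence $z_1,\ldots,z_s \in \C$ such that
\begin{equation}		\label{eq: crossing}
|z_1| < \delta, \qquad |z_{i+1}-z_i| < \delta \ \text{ for } i<s, \qquad |z_s| > 1-\delta.
\end{equation}

\begin{theorem}[Delocalization, general entries]		\label{thm: general}
  Let $D>0$. With probability at least $1-n^{-D}$, the following holds for all $\delta \in (0,1)$.
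  If $E$ is an invariant subspace of $A$ and $\spec(A|_E)$ contains no $\delta$-crossing, then
  \begin{equation}		\label{eq: general}
  \|v\|_\infty \le C \delta^{-15} \sqrt{\frac{\dim E \cdot \log n}{n}} \, \|v\|_2
  \quad \text{for all } v \in E.
  \end{equation}
  The constant $C$ is determined by $D$ and the law of $\xi$.
\end{theorem}

\begin{corollary}[Bulk and low-dimensional subspaces]		\label{cor: bulk}
  On the same event, \eqref{eq: general} holds whenever $\spec(A|_E)$ is contained in
  $\{|z| \le 1-\delta\}$ or in $\{|z| \ge \delta\}$. Moreover, every unit vector in every
  invariant subspace of dimension $k$ satisfies $\|v\|_\infty \le C k^{16} \sqrt{\log n/n}$.
\end{corollary}

For $k=1$ this recovers the sup-norm bound of \cite{CL} in the sub-gaussian case.

\begin{remark}[The remaining case]
  We expect the conclusion of Theorem~\ref{thm: smooth} to hold without smoothness, but we do not prove this.
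  For random signs, for example, our results leave open the high-dimensional subspaces whose
  eigenvalues form a fine chain from the origin to the edge.
\end{remark}

\subsection{Outline of the argument}
%.................

It is enough to bound the first coordinate of $v$. Write
\begin{equation}		\label{eq: blocks}
A = \begin{pmatrix} \alpha & a^* \\ b & B \end{pmatrix}, \qquad
v = \begin{pmatrix} v_1 \\ v' \end{pmatrix},
\end{equation}
where $B$ is a square matrix of order $m = n-1$. Let $v$ be a unit vector in an invariant subspace
of dimension $k$, and put $\e = \sqrt{k \log n/n}$. Then $p(A)v=0$ for a polynomial $p$ of degree $k$.
We regard the coefficients of $p$ as free parameters. Matrices that depend algebraically on $O(k)$
parameters have nets of size $n^{O(k)}$, however ill-conditioned the dependence may be.
So the Hanson--Wright inequality holds for all of them at once.

As a first consequence, $v$ lies in a low-dimensional subspace that is determined by $p$ and the last $m$
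rows of $A$. Testing the first row against this subspace gives $(Av)_1 = O(\e)$.
This would suffice if the restriction of $A$ to $E$ had a bounded inverse, but in general it does not.

We therefore turn to the first column. Apart from degenerate cases, $v' = r(B)b$, where $r$ is a rational
function of degree $k$ and $r(z) \sim v_1/z$ at infinity. Put $\tilde{r}(z) = z r(z) - v_1$. Then
\begin{equation}		\label{eq: outline}
m v_1 = \tr B r(B) - \tr \tilde{r}(B).
\end{equation}
The matrices $r(B)$ and $\tilde{r}(B)$ may have a few huge singular values. We suppress these by working
with orthogonal projections onto graphs. After this regularization, both traces in
\eqref{eq: outline} should be $O(\e n)$. For the first trace we prove this for all distributions,
by removing one row of $B$ at a time. The second trace measures the response of $v$ to a change of
the vector $Ba$. For smooth entries, integration by parts identifies it with a linear form in $a$,
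which is small. This gives Theorem~\ref{thm: smooth}.

For general entries we avoid the second trace. We extend the first bound to a family of estimates
with a holomorphic parameter $w$ in the unit disc. A contour integral then controls the part of $v$
with spectrum inside a contour, and the row estimate controls the part outside.
This requires a bound on the resolvent of $A|_E$ that does not depend on $n$ or $E$
(Theorem~\ref{thm: resolvent}).

Two of the devices we use come from \cite{RV deloc}. One is to test a row or column against a projection
that is independent of it. The other is to cap the large singular values of a matrix before applying
concentration; the graph projection is a smooth form of such a cap.

\medskip

Section~\ref{s: prelim} contains the uniform concentration inequality and some linear algebra.
The row and column estimates are proved in Sections~\ref{s: row} and \ref{s: column}, and
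Theorem~\ref{thm: smooth} in Section~\ref{s: smooth}. Section~\ref{s: resolvent} gives the resolvent bound,
from which Theorem~\ref{thm: general} is deduced in Section~\ref{s: general}.
The Appendix derives two auxiliary norm estimates from free probability.

\section{Notation and preliminaries}		\label{s: prelim}
%-------------------

The letters $C, c, C_1, \ldots$ and the constants implicit in $O(\cdot)$ denote positive numbers
determined by $D$ and the law of $\xi$. An assertion holds {\em with high probability} if, for every $D$,
its constants can be chosen so that it fails with probability at most $n^{-D}$ for large $n$.
Polynomially many such assertions with uniform constants can be imposed simultaneously.
We will use without comment the standard fact that $\|A\| \le C$ with high probability.

We write $\|\cdot\|$ and $\|\cdot\|_\HS$ for the operator and Hilbert--Schmidt norms,
$\|\cdot\|_{\psi_2}$ for the sub-gaussian norm, and $P_E$ for the orthogonal projection onto $E$.
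The inner product is $\langle x,y \rangle = x^* y$. The notation \eqref{eq: blocks} is kept throughout.

Both main theorems are trivial for bounded $n$. By symmetry and a union bound, it suffices to prove them
for the first coordinate and for a fixed dimension $k$. We set
$$
l = k \log n, \qquad \e = \sqrt{l/n}.
$$
We may assume that $\e$ is less than a small constant, as otherwise $\|v\|_\infty \le \|v\|_2$ suffices.
The letter $p$ always denotes a monic polynomial of degree $k$, and $q, q_1, q_2$ denote polynomials of
degree less than $k$. By the Cayley--Hamilton theorem, every invariant subspace of dimension $k$
is contained in $\ker p(A)$ for some $p$.

\subsection{Concentration over algebraic families}
%.................

Consider a family of matrices $H(\theta)$ with at most $3n$ rows and columns, where $\theta$ ranges over
a subset of $\R^{8k}$. We call it {\em tame} if the parameter set can be split into at most $n^C$ pieces,
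on each of which $H(\theta)$ is the quotient of a matrix polynomial by a non-vanishing scalar polynomial,
both of degree at most $n^C$. There is no restriction on the coefficients of these polynomials.
In our applications $\theta$ lists the real and imaginary parts of a complex number and of the
coefficients of $p, q_1, q_2$.

Sums, products, adjoints and blocks of tame families are tame, with a larger $C$.
So are Moore--Penrose inverses. Indeed, if $M$ has rank $\rho \ge 1$ and $\sigma_i$ are the elementary
symmetric functions of the eigenvalues of $M^*M$, then
$$
M^\dagger = \sigma_\rho^{-1} \sum_{i=0}^{\rho-1} (-1)^i \sigma_{\rho-1-i} (M^*M)^i M^*,
$$
see \cite{Decell}; and we can split the parameter set according to the rank.
In particular, the orthogonal projections onto the kernels of a tame family form a tame family.
Every family below is obtained from polynomial ones by a bounded number of these operations.

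We need the Hanson--Wright inequality \cite{RV HW} in its bilinear form \cite[Theorem~1]{PWL}.
The complex case follows by separating real and imaginary parts.

\begin{theorem}[Hanson--Wright inequality]		\label{thm: HW}
  Let $x,y$ be random vectors of dimension at most $n$ such that the pairs $(x_i,y_i)$ are independent
  and centered, and $\|x_i\|_{\psi_2}, \|y_i\|_{\psi_2} \le K/\sqrt{n}$.
  For a fixed matrix $H$ and $t \ge 1$, with probability at least $1-Ce^{-t}$,
  $$
  \Big| x^* H y - \sum_i H_{ii} \E \bar{x}_i y_i \Big|
  \le \frac{CK^2}{n} \big( \sqrt{t} \, \|H\|_\HS + t \|H\| \big).
  $$
\end{theorem}

The net in the next proof is built by counting sign patterns, a standard method in
learning theory \cite{GJ}.

\begin{lemma}[Uniform concentration]		\label{lem: uniform}
  Let $x,y$ be as in Theorem~\ref{thm: HW}, and fix a tame family.
  With high probability, the following bounds hold for all its members $H$,
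  whenever the dimensions agree.
  \begin{enumerate}[(i)]
    \item $\big| x^* H y - \sum_i H_{ii} \E \bar{x}_i y_i \big|
      \le CK^2 n^{-1} \big( \sqrt{l} \, \|H\|_\HS + l \|H\| \big)$.
    \item $\|Hx\|_2 \le CK \big( n^{-1/2} \|H\|_\HS + \e \|H\| \big)$.
    \item If $\E|x_i|^2 = 1/n$ for all $i$, $K \le C$ and $0 \preceq H \preceq I$, then
      $\tr H \le 2n \, x^*Hx + Cl$.
  \end{enumerate}
\end{lemma}

\begin{proof}
(i) The inequality is invariant under multiplication of $H$ by a scalar. After a union bound over the pieces,
we may therefore assume that $H(\theta)$ is a polynomial of degree at most $n^C$.
Let $h_\nu(\theta)$ run over the real and imaginary parts of its entries, and consider the real polynomials
$$
h_\nu \quad \text{and} \quad h_\nu^2 - (j/n^4)^2 \|H\|_\HS^2, \qquad 1 \le j \le n^4.
$$
By Warren's theorem \cite{Warren} (see also \cite{GJ}), $N$ polynomials of degree at most $\Delta$ in $d$
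real variables have at most $(C \Delta N)^d$ sign patterns in $\{-,0,+\}^N$.
Here this gives at most $e^{Cl}$ patterns. If $H(\theta) \ne 0$, the pattern determines each number
$h_\nu/\|H\|_\HS$ to within $n^{-4}$. Choosing one parameter for each pattern, we obtain a $2n^{-3}$-net
of the matrices $H/\|H\|_\HS$ in the Hilbert--Schmidt norm.

Apply Theorem~\ref{thm: HW} to every element of the net, with $t$ a large multiple of $l$.
By the same theorem, $\|x\|_2, \|y\|_2 \le CK$ with high probability.
So passing from the net to an arbitrary normalized matrix costs $O(K^2 n^{-3})$,
which is absorbed by the right hand side of (i).

(ii) Apply (i) to $H^*H$ with $y=x$, and use $\|H^*H\|_\HS \le \|H\| \|H\|_\HS$.

(iii) Since $\|H\|_\HS^2 \le \tr H$, part (i) gives $\tr H \le n \, x^*Hx + C\sqrt{l \tr H} + Cl$.
The middle term is at most $\frac12 \tr H + C' l$.
\end{proof}

We will apply this lemma conditionally, to families that are independent of $x$ and $y$.
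As it holds for all parameters at once, the parameters may afterwards be chosen to depend on the whole matrix $A$.

\subsection{Krylov subspaces and graphs}
%.................

For a square matrix $X$ and a vector $y$, let
$$
\KK(X,y) = \Span(y, Xy, \ldots, X^{k-1}y).
$$
If $X - \tilde{X} = y x^*$ for some vector $x$, then telescoping $X^i - \tilde{X}^i$ shows that
\begin{equation}		\label{eq: Krylov}
\KK(X,y) = \KK(\tilde{X},y) \supseteq \operatorname{range} \big( f(X) - f(\tilde{X}) \big)
\quad \text{whenever } \deg f \le k.
\end{equation}

For a subspace $\Gamma \subseteq \C^{N} \oplus \C^m$, we define its {\em blocks} $Y,G,Z$ by
$$
P_\Gamma = \begin{pmatrix} I-Y & G^* \\ G & Z \end{pmatrix}.
$$
For example, the graph of a matrix $F$ has $G = F(I+F^*F)^{-1}$ and $Y = F^*F(I+F^*F)^{-1}$.
So $G$ is a version of $F$ in which the large singular values have been suppressed.

\begin{lemma}[Blocks of a subspace]		\label{lem: blocks}
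  The blocks have norms at most $1$, the matrices $Y$ and $Z$ are positive semidefinite,
  and the following properties hold.
  \begin{enumerate}[(i)]
    \item $\|Y\|_\HS^2 + \|G\|_\HS^2 = \tr Y$ and
      $\|Z\|_\HS^2 + \|G\|_\HS^2 = \tr Z = \tr Y + \dim \Gamma - N$.
    \item $x^*Yx = \dist((x,0),\Gamma)^2$ for all $x$. If $(x,u) \in \Gamma$, then
      $x^*Yx \le \|u\|_2^2$ and $u = Gx + Zu$.
    \item Suppose $\Gamma$ has codimension at most $k$ in a subspace $\tilde{\Gamma}$ with blocks
      $\tilde{Y}, \tilde{G}, \tilde{Z}$. Then $G = \tilde{G}(I-Y) + \tilde{Z}G$, and the corresponding
      blocks differ by at most $k$ in the trace norm.
  \end{enumerate}
\end{lemma}

\begin{proof}
For (i), take traces of the diagonal blocks in $P_\Gamma^2 = P_\Gamma$, and use $\tr P_\Gamma = \dim \Gamma$.
For (ii), note that $Y$ is the upper left block of $I - P_\Gamma$, and that $P_\Gamma$ fixes $(x,u)$.
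For (iii), take the lower left block in $P_{\tilde{\Gamma}} P_\Gamma = P_\Gamma$, and note that
$P_{\tilde{\Gamma}} - P_\Gamma$ is a projection of rank at most $k$.
\end{proof}

\section{Removing a row}		\label{s: row}
%--------------

We start with a crude bound on multiplicities. It allows us to treat discrete distributions
without any assumption of general position.

\begin{lemma}[Kernels of polynomials]		\label{lem: kernel}
  Let $A^\circ$ be the matrix $A$ with its first row replaced by zero. With high probability,
  $\dim \ker p(A^\circ) \le Cl$ and $\dim \ker p(B) \le Cl$ for all $p$.
\end{lemma}

\begin{proof}
Let $U_j(z)$ be the kernel of the matrix obtained from $A-z$ by replacing its $j$-th row with $e_j^*$.
The projections onto $U_j(z)$, $z \in \C$, form a tame family that is independent of the $j$-th row of $A$.
Apply Lemma~\ref{lem: uniform}(iii) with $k=1$ and $x = A^*e_j$. With high probability, for all $j$ and $z$,
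$$
A^* e_j \perp U_j(z) \quad \text{implies} \quad \dim U_j(z) \le C \log n.
$$
If $A-z$ is singular, then one of its rows, say the $j$-th, is a linear combination of the others.
In that case $U_j(z) = \ker(A-z) \cap e_j^\perp$, and $(Au)_j = z u_j = 0$ for $u \in U_j(z)$.
Therefore $\dim \ker(A-z) \le C \log n + 1$ for all $z$.

Replacing a row or a column by zero is a perturbation of rank one. So all eigenspaces of $A^\circ$ and $B$
have dimension $O(\log n)$ too. It remains to write $p$ as a product of $k$ linear factors.
\end{proof}

\begin{proposition}[Row estimate]		\label{prop: row}
  With high probability, for all $p$ and all $v \in \ker p(A)$,
  $$
  |(Av)_1| \le C \e \|v\|_2.
  $$
\end{proposition}

\begin{proof}
By \eqref{eq: Krylov}, $\ker p(A)$ is contained in the subspace
$$
W = \{ u :\; p(A^\circ) u \in \KK(A^\circ, e_1) \}.
$$
Lemma~\ref{lem: kernel} gives $\dim W \le k + Cl$. As $p$ varies, the projections $P_W$ form a tame family
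that is independent of the first row of $A$. So Lemma~\ref{lem: uniform}(ii) yields
$\|P_W A^* e_1\|_2 \le C\e$. Finally, $(Av)_1 = \langle P_W A^* e_1, v \rangle$.
\end{proof}

\section{Removing a column}		\label{s: column}
%--------------

\subsection{The graph attached to a vector}
%.................

For polynomials $p$ and $q$, define
$$
\Gamma(p,q) = \{ (x,u) \in \C^m \oplus \C^m :\; p(B)u = q(B)x \}.
$$
When $p(B)$ is invertible, this is the graph of the rational function $q/p$ evaluated at $B$.
Its blocks form tame families determined by $B$. Since $\dim \Gamma(p,q) \le m + \dim \ker p(B)$,
Lemmas~\ref{lem: blocks}(i) and \ref{lem: kernel} show that with high probability
\begin{equation}		\label{eq: Z via Y}
\tr Z \le \tr Y + Cl \quad \text{for all } p,q.
\end{equation}

Let $v \in \ker p(A)$. The divided difference $(p(z)-p(t))/(z-t)$ is a polynomial in $z$ and $t$.
Substituting $t = A$ and applying the result to $v$, we obtain a vector polynomial
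$h(z) = (h_1(z), h'(z))$ of degree less than $k$ such that $(z-A)h(z) = p(z)v$.
(As in \eqref{eq: blocks}, the prime denotes the last $m$ coordinates.) In block form,
\begin{align}
p(z) v_1 &= (z-\alpha) h_1(z) - a^* h'(z),		\label{eq: top} \\
p(z) v' &= (z-B) h'(z) - h_1(z) b.				\label{eq: bottom}
\end{align}
Set $q_v = -h_1$. The substitution $\sum z^i f_i \mapsto \sum B^i f_i$ annihilates every vector
polynomial of the form $(z-B)f(z)$. Applied to \eqref{eq: bottom}, it gives $p(B)v' = q_v(B)b$, that is,
\begin{equation}		\label{eq: in graph}
(b,v') \in \Gamma(p,q_v).
\end{equation}
By Lemma~\ref{lem: blocks}(ii), the block $Y$ of this subspace satisfies $b^*Yb \le \|v\|_2^2$.
Since $b$ is independent of $B$, Lemma~\ref{lem: uniform}(iii) now gives the following.

\begin{lemma}[Size of the graph]		\label{lem: size}
  With high probability, for all $p$ and all $v \in \ker p(A)$, the block $Y$ of $\Gamma(p,q_v)$ satisfies
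  $\tr Y \le 2n\|v\|_2^2 + Cl$.
\end{lemma}

\subsection{A trace inequality}
%.................

Let $r_j^*$ be the $j$-th row of $B$, and let $B_j = B - e_j r_j^*$. For $|w| \le 1$ put
\begin{equation}		\label{eq: kappa}
Q = (I - wB^*)^{-1}, \qquad Q_j = (I - wB_j^*)^{-1}, \qquad
\kappa = \max \big( 1, \|Q\|, \max_j \|Q_j\| \big).
\end{equation}
We consider only those $w$ for which these inverses exist. Theorem~\ref{thm: smooth} needs only $w=0$,
in which case $Q = Q_j = I$ and $\kappa = 1$.

If $\tr Y = O(l)$, the Cauchy--Schwarz inequality gives $\tr BG = O(\sqrt{nl})$.
The next result improves this to $O(l)$. Its proof follows the familiar leave-one-out scheme for resolvents,
with Lemma~\ref{lem: blocks}(iii) in place of the resolvent identity.

\begin{theorem}[Trace inequality]		\label{thm: trace}
  Fix a constant $C_1$. With high probability, the following holds for all $p,q,w$.
  If the blocks of $\Gamma(p,q)$ satisfy $\tr Y \le C_1 l$, then
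  $$
  |\tr Q(B-w)G| \le C \kappa^3 l.
  $$
  Moreover, for all $w$, the diagonal entries of $Q$ satisfy $|Q_{jj} - 1| \le C \kappa^2 \e$.
\end{theorem}

\begin{proof}
We first enlarge $\Gamma = \Gamma(p,q)$ to a subspace that does not depend on $r_j$. Let
$$
\Gamma_j = \{ (x,u) :\; p(B_j)u - q(B_j)x \in \KK(B_j,e_j) \},
$$
and denote its blocks by $Y_j, G_j, Z_j$. By \eqref{eq: Krylov}, replacing $B_j$ with $B$ in this
definition gives the same subspace. Hence $\Gamma$ is a subspace of $\Gamma_j$ of codimension at most $k$.
By \eqref{eq: Z via Y} and Lemma~\ref{lem: blocks}, all blocks of $\Gamma$ and $\Gamma_j$
have Hilbert--Schmidt norm $O(\sqrt{l})$. Also $(e_j,0) \in \Gamma_j$, so
\begin{equation}		\label{eq: Gj ej}
G_j e_j = 0.
\end{equation}

The families $G_j$, $Z_j$, $Q_j$ are tame and independent of $r_j$. By Lemma~\ref{lem: uniform},
with high probability we have for all $j$ and all admissible parameters
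\begin{gather}
\|G_j^* r_j\|_2 + \|Z_j r_j\|_2 \le C\e, \qquad |e_j^* Q_j r_j| \le C\kappa\e,	\label{eq: linear} \\
r_j^* G_j Q_j r_j = \frac{1}{n} \tr G_j Q_j + O(\kappa \e^2).					\label{eq: quadratic}
\end{gather}

Next, $B^* = B_j^* + r_j e_j^*$ implies $Q - Q_j = w Q_j r_j e_j^* Q$. Since $B_j^* e_j = 0$,
we have $Q_j e_j = e_j$, and thus
\begin{equation}		\label{eq: Q ej}
Q e_j = e_j + w Q_{jj} Q_j r_j.
\end{equation}
The $j$-th coordinate of this identity and \eqref{eq: linear} give $|Q_{jj}-1| \le C\kappa^2\e$.
This bound does not involve $p$ or $q$.

Now we compute $\tr BGQ = \sum_j r_j^* G Q e_j$. By Lemma~\ref{lem: blocks}(iii),
\begin{equation}		\label{eq: three terms}
r_j^* G Q e_j = r_j^* G_j Q e_j - \langle G_j^* r_j, YQe_j \rangle + \langle Z_j r_j, GQe_j \rangle.
\end{equation}
By \eqref{eq: linear} and the Cauchy--Schwarz inequality, the last two terms contribute to the sum over $j$
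at most
$$
C \e \sqrt{n} \, \big( \|YQ\|_\HS + \|GQ\|_\HS \big) \le C \kappa l.
$$
By \eqref{eq: Gj ej} and \eqref{eq: Q ej}, the first term in \eqref{eq: three terms} equals
$w Q_{jj} \, r_j^* G_j Q_j r_j$. The matrix $G-G_j$ has trace norm at most $k$, and $Q-Q_j$ has rank at most one.
So $|\tr G_jQ_j - \tr GQ| \le (k+2)\kappa$. Put $\tau = n^{-1} \tr GQ$, and note that
$|\tau| \le n^{-1} \|G\|_\HS \|Q\|_\HS \le C\kappa\e$. Then \eqref{eq: quadratic} gives
$$
r_j^* G_j Q e_j = w Q_{jj} \big( \tau + O(\kappa\e^2) \big) = w\tau + O(\kappa^3\e^2).
$$
Summing over the $n-1$ values of $j$, we obtain $\tr BGQ = w \tr GQ + O(\kappa^3 l)$, as claimed.
\end{proof}

\subsection{The column estimate}
%.................

\begin{proposition}[Column estimate]		\label{prop: column}
  With high probability, for all $p$, all $v \in \ker p(A)$ and all $w$,
  $$
  |b^* Q (B-w) v'| \le C \kappa^3 \e \|v\|_2
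  \quad \text{and} \quad
  |b^*Qb - 1| \le C \kappa^2 \e.
  $$
\end{proposition}

\begin{proof}
By homogeneity we may assume that $\|v\|_2 = \e$. Let $Y,G,Z$ be the blocks of $\Gamma(p,q_v)$.
By Lemma~\ref{lem: size} and \eqref{eq: Z via Y}, both $\tr Y$ and $\tr Z$ are $O(l)$.
Put $M = Q(B-w)$, so that $\|M\| \le C\kappa$. By \eqref{eq: in graph} we have $v' = Gb + Zv'$, and hence
$$
b^*Mv' = b^*MGb + \langle ZM^*b, v' \rangle.
$$
The families $MG$ and $ZM^*$ are tame and independent of $b$. Lemma~\ref{lem: uniform} gives
$$
b^*MGb = \frac{1}{n} \tr MG + O(\kappa\e^2), \qquad \|ZM^*b\|_2 \le C\kappa\e.
$$
By Theorem~\ref{thm: trace}, $|b^*Mv'| \le C\kappa^3\e^2$, which is the first claim.
For the second, Lemma~\ref{lem: uniform}(i) gives $b^*Qb = n^{-1} \tr Q + O(\kappa\e)$,
and the diagonal of $Q$ was estimated in Theorem~\ref{thm: trace}.
\end{proof}

\section{Proof of Theorem~\ref{thm: smooth}}		\label{s: smooth}
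%--------------

With high probability, $1/2 \le \|a\|_2 \le 2$ and $|\alpha| \le C\e$. We single out the action of $B$
in the direction of $a$ by setting
$$
x = \frac{a}{\|a\|_2}, \qquad g = Bx, \qquad B_0 = B - gx^*.
$$
For discrete entries, $a$ and $B_0$ may determine $g$. For smooth entries they do not,
and this is the only place where smoothness enters.

\subsection{Integration by parts}
%.................

The next lemma is a conditional form of Stein's identity.

\begin{lemma}[Score vector]		\label{lem: score}
  Let $K = C\sqrt{\log n}$ if $\xi$ is smooth, and $K = C$ if $\xi$ has a Gaussian component.
  There exist a $\sigma$-algebra $\FF$, with respect to which $\alpha$, $a$ and $B_0$ are measurable,
  and an $m \times m$ random matrix $S$ with the following properties.
  \begin{enumerate}[(i)]
    \item The pair $(B,S)$ is independent of $(\alpha,a,b)$, and $\|S\| \le C$ with high probability.
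    \item Put $s = Sx$, $\mu = \E[g \,|\, \FF]$ and $\tilde{g} = g-\mu$.
      The vector $b$ is independent of $(\FF, s, \tilde{g})$. Conditionally on $\FF$,
      the pairs $(s_i,\tilde{g}_i)$ are independent and centered, and
      $\E[\bar{s}_i \tilde{g}_i \,|\, \FF] = 1/n$.
    \item With high probability, the conditional sub-gaussian norms of all $s_i$ and $\tilde{g}_i$
      are at most $K/\sqrt{n}$.
  \end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $\xi$ has a Gaussian component. Write $B = B^{\zeta} + \sigma B^{\gamma}$ accordingly.
Let $S = \sigma^{-1} B^{\gamma}$, and let $\FF$ be generated by $\alpha$, $a$, $B^{\zeta}$ and
$B^{\gamma}(I-xx^*)$. By rotation invariance, $\sqrt{n} \, B^{\gamma} x$ is a standard Gaussian vector
independent of $\FF$. Since $s = \sigma^{-1} B^{\gamma} x$ and $\tilde{g} = \sigma B^{\gamma} x$,
all claims follow.

Now let $\xi$ be smooth. In the real case put $\varrho = -f'/f$, and let $\partial$ be the ordinary derivative.
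In the complex case, if $f_1, f_2$ are the densities of $\re \xi$ and $\im \xi$, put
$$
\varrho(z) = -\frac12 \Big( \frac{f_1'}{f_1}(\re z) + \mathrm{i} \, \frac{f_2'}{f_2}(\im z) \Big),
$$
and let $\partial = \partial/\partial z$. In both cases $\varrho(\xi)$ is centered and sub-gaussian, and
$\E \overline{\varrho(\xi)} \, \phi(\xi) = \E \partial\phi(\xi)$ for continuously differentiable
functions $\phi$ that grow at most polynomially, together with their first derivatives.
Index the entries of $B$ as $n^{-1/2}\xi_{ij}$, and let $S = n^{-1/2}(\varrho(\xi_{ij}))$. Then (i) holds.

Let $\FF$ be generated by $\alpha$, $a$ and $B_0$. Given $a$, the variables $s_i$, $g_i$ and the $i$-th row
of $B_0$ are functions of the $i$-th row of $B$. This gives the independence claims in (ii).
The operator $\sum_j \bar{x}_j \, \partial/\partial\xi_{ij}$ annihilates every smooth function $\phi$
of the $i$-th row of $B_0$, because adding a multiple of $x^*$ to a row of $B$ does not change $B_0$.
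It maps $g_i$ to $n^{-1/2}$. So for compactly supported $\phi$, conditionally on $a$,
$$
\E \bar{s}_i \phi = 0 \quad \text{and} \quad \E \bar{s}_i g_i \phi = \frac{1}{n} \E \phi.
$$
This proves (ii).

Finally, $\E \exp(cn(|s_i|^2 + |g_i|^2)) \le 2$, since $x$ is a unit vector independent of $B$.
By Markov's inequality, with high probability the conditional expectations of these exponentials
given $\FF$ are at most $n^C$ for all $i$. By Jensen's inequality, they become at most $2$
once the exponent is divided by a large multiple of $\log n$. Centering $g_i$ changes its sub-gaussian norm
by at most a constant factor, and (iii) follows.
\end{proof}

\subsection{A graph with two inputs}
%.................

Let $v \in \ker p(A)$ and $\|v\|_2 = \e$. With $h$ as in \eqref{eq: top} and \eqref{eq: bottom}, set
$$
q_1 = -h_1, \qquad q_2 = -x^*h', \qquad M = B_0 - \alpha.
$$
Consider the subspace of $\C^{2m} \oplus \C^m$ given by
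$$
\Gamma_0 = \{ (y_1,y_2,u) :\; p(B_0)u = q_1(B_0)y_1 + q_2(B_0)y_2 \}.
$$
Denote its blocks by $Y$, $G = (G_1 \; G_2)$ and $Z$. As functions of $(p,q_1,q_2)$, they form tame
families that are measurable with respect to $\FF$.

Write $B = B_0 + gx^*$ in \eqref{eq: bottom}, and substitute $B_0$ for $z$ as in the proof of
\eqref{eq: in graph}. This shows that $(b,g,v') \in \Gamma_0$. Therefore
\begin{equation}		\label{eq: representation}
v' = G_1 b + G_2 \tilde{g} + G_2 \mu + Zv'.
\end{equation}
Equation \eqref{eq: top} reads $v_1 p = -(z-\alpha) q_1 + \|a\|_2 \, q_2$. So
$(-My, \|a\|_2 \, y, v_1 y) \in \Gamma_0$ for every $y \in \C^m$, and Lemma~\ref{lem: blocks}(ii) gives
\begin{equation}		\label{eq: identity}
v_1 (I-Z) = \|a\|_2 \, G_2 - G_1 M.
\end{equation}
The trace of this identity is the regularized form of \eqref{eq: outline}.

\begin{lemma}[Size of the graph with two inputs]		\label{lem: two inputs}
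  With high probability, $\tr Z \le Cl$ for all $p$ and $v$ as above.
  Consequently $G_1$, $G_2$ and $Z$ have Hilbert--Schmidt norms $O(\sqrt{l})$.
\end{lemma}

\begin{proof}
The vector $\tilde{v} = (A-\alpha)v/\|a\|_2$ belongs to $\ker p(A)$ and has norm $O(\e)$.
The vector polynomial attached to it is $(A-\alpha)h/\|a\|_2$, whose first coordinate is $x^*h'$.
Thus $q_1 = q_v$ and $q_2 = q_{\tilde{v}}$. By Lemma~\ref{lem: size}, the $Y$-blocks of
$\Gamma(p,q_1)$ and $\Gamma(p,q_2)$ have traces $O(l)$.

Define $\Gamma$ in the same way as $\Gamma_0$, with $B$ in place of $B_0$.
It contains copies of $\Gamma(p,q_1)$ and $\Gamma(p,q_2)$, obtained by setting $y_2=0$ and $y_1=0$.
By the distance formula in Lemma~\ref{lem: blocks}(ii), applied to the coordinate vectors,
the $Y$-block of $\Gamma$ has trace $O(l)$. So does its $Z$-block, because $\dim \Gamma \le 2m + Cl$
by Lemma~\ref{lem: kernel}. Finally, by \eqref{eq: Krylov}, both $\Gamma$ and $\Gamma_0$ are subspaces
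of codimension at most $k$ in
$$
\{ (y_1,y_2,u) :\; p(B)u - q_1(B)y_1 - q_2(B)y_2 \in \KK(B,g) \}.
$$
Parts (iii) and (i) of Lemma~\ref{lem: blocks} complete the proof.
\end{proof}

\subsection{Estimating the two traces}
%.................

We apply Lemma~\ref{lem: uniform} conditionally on $\FF$ to the vectors $b$, $s$ and $\tilde{g}$.
All bounds below hold with high probability, simultaneously for all $p$ and $v$.

Part (ii) of that lemma shows that the vectors $G_1 b$, $G_2 \tilde{g}$, $Zs$ and $ZM^*b$ have norms $O(K\e)$.
Then \eqref{eq: representation} forces $\|G_2\mu\|_2 \le CK\e$. The row vectors $(G_2\mu)^*$ and $(MG_2\mu)^*$
also form tame $\FF$-measurable families. So another application of part (ii) gives
$$
|s^* G_2 \mu| + |b^* M G_2 \mu| \le CK^2\e^2.
$$
Part (i), together with Lemma~\ref{lem: score}(ii), gives
\begin{align*}
s^* G_2 \tilde{g} &= \frac{1}{n} \tr G_2 + O(K^2\e^2), & s^* G_1 b &= O(K^2\e^2), \\
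b^* M G_1 b &= \frac{1}{n} \tr MG_1 + O(K^2\e^2), & b^* M G_2 \tilde{g} &= O(K^2\e^2).
\end{align*}
Multiplying \eqref{eq: representation} by $s^*$ and by $b^*M$, we conclude that
$$
s^*v' = \frac{1}{n} \tr G_2 + O(K^2\e^2), \qquad
b^*Mv' = \frac{1}{n} \tr MG_1 + O(K^2\e^2).
$$
So the trace of \eqref{eq: identity} yields
\begin{equation}		\label{eq: v1}
\frac{m - \tr Z}{n} \, v_1 = \langle Sa, v' \rangle - b^*Mv' + O(K^2\e^2).
\end{equation}

It remains to bound the first two terms on the right. By \eqref{eq: in graph}, $v'$ belongs to
$$
W = \{ u :\; p(B)u \in \KK(B,b) \},
$$
and $\dim W \le Cl$ by Lemma~\ref{lem: kernel}. The family $P_W S$ is tame and independent of $a$.
So Lemma~\ref{lem: uniform}(ii) gives
$$
|\langle Sa, v' \rangle| \le \|P_W S a\|_2 \, \|v'\|_2 \le C\e^2.
$$
Further,
$$
b^*Mv' = b^*Bv' - (b^*g)(x^*v') - \alpha \, b^*v'.
$$
The first term is $O(\e^2)$ by Proposition~\ref{prop: column} with $w=0$.
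The second is $O(\e^2)$ by Proposition~\ref{prop: row}, since $a^*v' = (Av)_1 - \alpha v_1$
and $|b^*g| \le C$. The third is $O(\e^2)$ because $|\alpha| \le C\e$.

Since $\e$ is small, Lemma~\ref{lem: two inputs} gives $m - \tr Z \ge n/2$. Thus \eqref{eq: v1} implies
$$
|v_1| \le CK^2\e^2 = CK^2 \sqrt{\frac{k \log n}{n}} \, \|v\|_2.
$$
The two values of $K$ in Lemma~\ref{lem: score} give the two assertions of Theorem~\ref{thm: smooth}.
\qed

\section{Resolvents of restrictions to invariant subspaces}		\label{s: resolvent}
%--------------

The resolvent of a non-normal matrix can be very large even far from the spectrum.
We now show that this does not happen for any restriction of $A$. The result may be viewed as a
quantitative, finite-dimensional counterpart of the decomposability of the circular operator,
which is due to Dykema and Haagerup \cite{DH}. From here on, $\xi$ need not be smooth.

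\begin{theorem}[Resolvent bound]		\label{thm: resolvent}
  With high probability, the following holds for all invariant subspaces $E$ of $A$,
  all $|w_0| \le 1$ and all $n^{-1/30} \le d \le 1$.
  If $T = A|_E$ has no eigenvalues in the disc $|w-w_0| < d$, then
  $$
  \|(T-w_0)^{-1}\| \le C d^{-2}.
  $$
\end{theorem}

\begin{proof}
Fix a unit vector $v \in E$, and let $y(w) = (T-w)^{-1}v$. This function is holomorphic in the disc,
and $(A-w)y(w) = v$.

{\em Step 1: a polynomial bound.}
Tao and Vu \cite[Theorem~2.1]{TV} proved that for every $D'>0$ there is $\beta>0$ such that,
for each fixed $|w| \le 2$, the event $\|(A-w)^{-1}\| > n^\beta$ has probability $O(n^{-D'})$.
We take $D'$ large. By Fubini's theorem and Markov's inequality, with high probability the set
$$
\mathcal{Z} = \{ |w| \le 2 :\; \|(A-w)^{-1}\| > n^\beta \}
$$
has area at most $n^{-2}$. Outside $\mathcal{Z}$ we have $\|y(w)\|_2 \le n^\beta$.
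Everywhere in the disc $|w-w_0| \le d/2$ we have
$$
\|y(w)\|_2 \le \frac{\|T-w\|^{\dim E-1}}{|\det(T-w)|} \le (C/d)^n \le n^n.
$$
The function $\log \|y(w)\|_2$ is subharmonic. Averaging it over discs of radius $d/4$, we get
\begin{equation}		\label{eq: a priori}
\log \|y(w)\|_2 \le \beta \log n + \frac{C n \log n}{n^2 d^2} \le (\beta+1) \log n
\quad \text{for } |w-w_0| \le d/4.
\end{equation}

{\em Step 2: doubling.}
We use an iteration of the kind introduced by Domar \cite{Domar}.
Suppose $\|y(w)\|_2 = \Lambda \ge 1$. Put $\eta = \max(\Lambda^{-1}, n^{-1/14})$ and $\rho = C_2\sqrt{\eta}$,
where $C_2$ is the constant in Proposition~\ref{prop: orthogonal}. Assume that $|w-w_0| + \rho \le d/4$.
By the maximum principle, there is a point $\tilde{w}$ with $|\tilde{w}-w| = \rho$ and
$$
|\langle y(w), y(\tilde{w}) \rangle| \ge \Lambda^2.
$$
In particular $\|y(\tilde{w})\|_2 \ge \Lambda$. After normalization, $y(w)$ and $y(\tilde{w})$ are therefore
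approximate eigenvectors of $A$ with errors at most $\eta$. Proposition~\ref{prop: orthogonal} gives
$\Lambda^2 \le \frac12 \Lambda \|y(\tilde{w})\|_2$, that is, $\|y(\tilde{w})\|_2 \ge 2\Lambda$.

Now suppose that $\|y(w_0)\|_2 \ge C_3 d^{-2}$, and repeat this step $N = \lceil (\beta+2)\log_2 n \rceil$
times, starting from $w_0$. The sum of the radii is at most
$$
C_2 \sum_{i=0}^{N-1} \big( 2^{-i/2} C_3^{-1/2} d + n^{-1/28} \big) \le d/4
$$
if $C_3$ and $n$ are large. So every step is legitimate. We arrive at a point where
$\|y\|_2 \ge n^{\beta+2}$, which contradicts \eqref{eq: a priori}.
\end{proof}

\section{Proof of Theorem~\ref{thm: general} and Corollary~\ref{cor: bulk}}		\label{s: general}
%--------------

\begin{proof}[Proof of Theorem~\ref{thm: general}]
We may assume that $\delta \ge 4n^{-1/30}$, since otherwise the right hand side of \eqref{eq: general}
exceeds $\|v\|_2$ for large $C$. None of the events used below depends on $\delta$ or $E$.

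We first bound the quantity $\kappa$ from \eqref{eq: kappa}. Apply Proposition~\ref{prop: outside},
after rescaling, to $B$ and to its principal submatrices of order $m-1$.
Up to a permutation of the coordinates, $I - \bar{w}B_j$ is block triangular. Its diagonal blocks are $1$
and $I - \bar{w}B^{(j)}$, where $B^{(j)}$ is such a submatrix, and its off-diagonal block has norm
at most $\|A\|$. Hence, with high probability,
\begin{equation}		\label{eq: kappa bound}
\kappa \le C\delta^{-2} \quad \text{for all } |w| \le 1-\delta/2.
\end{equation}

Let $E$ be as in the theorem with $\dim E = k$, let $T = A|_E$, and let $v \in E$ be a unit vector.
Denote by $\Sigma$ the set of endpoints of all sequences in $\spec(T)$ that satisfy the first two conditions
in \eqref{eq: crossing}. Since there is no $\delta$-crossing, $\Sigma \subseteq \{|z| \le 1-\delta\}$.
All other eigenvalues of $T$ are at distance at least $\delta$ from $\Sigma \cup \{0\}$.

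Divide the plane into closed squares of side $\delta/8$. Let $\Omega$ be the union of those at distance
at most $\delta/4$ from $\Sigma$; it is empty if $\Sigma$ is. Every point of $\Omega$ is within $\delta/2$
of $\Sigma$. So $\Omega \subseteq \{|w| \le 1-\delta/2\}$ and $\Omega \cap \spec(T) = \Sigma$.
The boundary of $\Omega$ has length at most $C/\delta$, and its distance from $\spec(T)$ is at least $\delta/4$.
By Theorem~\ref{thm: resolvent}, the vector $y(w) = (T-w)^{-1}v$ satisfies
$\|y(w)\|_2 \le C\delta^{-2}$ on $\partial\Omega$. We decompose $v$ using the Riesz projection:
$$
v = v^{\mathrm{in}} + v^{\mathrm{out}}, \qquad
v^{\mathrm{in}} = -\frac{1}{2\pi \mathrm{i}} \oint_{\partial\Omega} y(w) \, dw.
$$
Both parts have norm $O(\delta^{-3})$.

{\em The inner part.}
The last $m$ coordinates of the equation $v = (A-w)y(w)$ read $v' = y_1(w) b + (B-w) y(w)'$.
Multiply this by $b^*Q$, and apply Proposition~\ref{prop: column} to the vector $y(w) \in E$.
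In view of \eqref{eq: kappa bound}, we obtain
$$
b^* (I-wB^*)^{-1} v' = y_1(w) + O(\delta^{-8}\e), \qquad w \in \partial\Omega.
$$
The left hand side is holomorphic in a neighborhood of $\Omega$, so its integral over $\partial\Omega$ vanishes.
It follows that $|v^{\mathrm{in}}_1| \le C\delta^{-9}\e$.

{\em The outer part.}
The vector $v^{\mathrm{out}}$ lies in an invariant subspace of $E$ with no eigenvalues in the disc
$|z| < \delta$. By Theorem~\ref{thm: resolvent}, we can write $v^{\mathrm{out}} = Au$ with $u \in E$ and
$\|u\|_2 \le C\delta^{-5}$. Proposition~\ref{prop: row} gives $|v^{\mathrm{out}}_1| \le C\delta^{-5}\e$.

Thus $|v_1| \le C\delta^{-9}\e$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: bulk}]
Neither of the sets $\{|z| \le 1-\delta\}$ and $\{|z| \ge \delta\}$ contains a $\delta$-crossing.
For the last claim, take $\delta = 1/(k+1)$. A shortest $\delta$-crossing in a set of at most $k$ points
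would consist of distinct points. Its endpoint would then satisfy $|z_s| < k\delta = 1-\delta$,
which is impossible.
\end{proof}

\appendix

\section{Comparison with the circular operator}		\label{app}
%--------------

Sections~\ref{s: resolvent} and \ref{s: general} used the following two estimates.
The first is well known in sharper forms, see e.g.\ \cite{AEK2}. For overlaps of individual singular vectors,
much finer results than the second are proved in \cite{CEX}, but we need a bound that covers
all approximate eigenvectors.

\begin{proposition}[Resolvent outside the disc]		\label{prop: outside}
  With high probability, for all $|w| \le 1-n^{-1/30}$ we have $\|(I-wA)^{-1}\| \le 2(1-|w|)^{-2}$.
\end{proposition}

\begin{proposition}[Approximate eigenvectors]		\label{prop: orthogonal}
  There is an absolute constant $C_2$ for which the following holds with high probability.
  Let $n^{-1/14} \le \eta \le 1$, $|z_1|, |z_2| \le 2$ and $|z_1-z_2| \ge C_2\sqrt{\eta}$.
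  If $u_1, u_2$ are unit vectors with $\|(A-z_i)u_i\|_2 \le \eta$, then $|\langle u_1,u_2 \rangle| \le 1/2$.
\end{proposition}

We deduce both from the results of Bandeira, Boedihardjo and van Handel \cite[Theorem~2.1]{BBvH}
and of Brailovskaya and van Handel \cite[Theorem~2.6]{BvH}, which combine as follows.
Let $H$ be a self-adjoint $N \times N$ random matrix such that $H - \E H$ is a sum of independent centered
self-adjoint matrices of norm at most $\rho$. Put $\sigma^2 = \|\E(H-\E H)^2\|$, and let $\nu^2$ be the norm
of the covariance matrix of the entries of $H$. Write the Gaussian matrix with the same mean and covariance
as $\E H + \sum_i \gamma_i H_i$, with independent real standard Gaussians $\gamma_i$.
Let $H_\free$ be obtained by replacing the $\gamma_i$ with free standard semicircular operators.

\begin{theorem}[Intrinsic freeness \cite{BBvH, BvH}]		\label{thm: free}
  For $t>0$, with probability at least $1-(N+1)e^{-t}$, every eigenvalue of $H$ is within
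  $$
  C \big( \sqrt{\nu\sigma} \, \log^{3/4} N + \nu\sqrt{t} + \rho^{1/3}\sigma^{2/3}t^{2/3} + \rho t \big)
  $$
  of $\spec(H_\free)$. The constant $C$ is absolute.
\end{theorem}

For an operator $X$ between Hilbert spaces, write $s(X) = \inf_{\|u\|=1} \|Xu\|$.

\begin{lemma}[Comparison of pencils]		\label{lem: comparison}
  There are isometries $L,R$ of a Hilbert space with $R^*L=0$ such that the following holds with
  high probability. For all matrices $\Theta_0, \Theta_1$ of the same size, at most $3 \times 3$,
  and of norm at most $10$,
  $$
  s(\Theta_0 \otimes I + \Theta_1 \otimes A)^2
  \ge s\big( \Theta_0 \otimes I + \Theta_1 \otimes (L+R^*) \big)^2 - n^{-1/7}.
  $$
\end{lemma}

\begin{proof}
Truncate the real and imaginary parts of $\xi$ at level $\log n$, and restore their means and variances
by affine maps. With high probability this changes $A$ by at most $1/n$ in norm.
The pairs $(\Theta_0,\Theta_1)$ have a $(1/n)$-net of polynomial size. So it suffices to treat a fixed pair
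and entries bounded by $C\log n/\sqrt{n}$, provided that we obtain an error $o(n^{-1/7})$.

Let $X = \Theta_0 \otimes I + \Theta_1 \otimes A$ and
$$
H = \begin{pmatrix} I & X \\ X^* & -I \end{pmatrix}.
$$
By the Schur complement formula, the part of $\spec(H)$ in $(-\infty,1)$ consists of the numbers
$-\sqrt{1+\lambda}$ with $\lambda \in \spec(X^*X)$. The same is true for $H_\free$ and its corner $X_\free$.
Here $\sigma \le C$, $\nu \le C/\sqrt{n}$ and $\rho \le C\log n/\sqrt{n}$.
So Theorem~\ref{thm: free} with $t = C\log n$ gives
$$
s(X)^2 \ge s(X_\free)^2 - Cn^{-1/6}\log n.
$$

It remains to identify $X_\free = \Theta_0 \otimes I + \Theta_1 \otimes A_\free$.
Let $\sigma_1^2, \sigma_2^2$ be the variances of $\re \xi$ and $\im \xi$.
Realize the semicircular operators on the full Fock space as $\ell_{ijr} + \ell_{ijr}^*$, $r=1,2$,
where the creation operators $\ell_{ijr}$ are isometries with mutually orthogonal ranges.
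Then $A_\free = L + R_0^*$, where
$$
L = \frac{1}{\sqrt{n}} \sum_{i,j} e_ie_j^* \otimes (\sigma_1 \ell_{ij1} + \mathrm{i} \sigma_2 \ell_{ij2}),
\quad
R_0 = \frac{1}{\sqrt{n}} \sum_{i,j} e_je_i^* \otimes (\sigma_1 \ell_{ij1} - \mathrm{i} \sigma_2 \ell_{ij2}).
$$
Direct multiplication gives $L^*L = R_0^*R_0 = I$ and $R_0^*L = \vartheta I$, where
$\vartheta = (\sigma_1^2-\sigma_2^2)/n$. Hence $R = (R_0 - \vartheta L)/\sqrt{1-\vartheta^2}$ is an isometry
with $R^*L=0$ and $\|R-R_0\| = O(1/n)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: outside}]
Since $R^*L=0$, we have
$$
I - w(L+R^*) = (I-wR^*)(I-wL).
$$
Thus $s(I-w(L+R^*)) \ge (1-|w|)^2$. Now apply Lemma~\ref{lem: comparison}, and note that
$(1-|w|)^4 \ge n^{-2/15} \ge 2n^{-1/7}$ for large $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: orthogonal}]
We first prove a similar statement for $L+R^*$. Suppose that $\|u_i\| \le 1$ and
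$\|(L+R^*-z_i)u_i\| \le 4\eta$ for $i=1,2$. The operator $\Pi = I - LL^* - RR^*$ is an orthogonal projection, and
$$
(L-z_1)^*(L-z_2) = (L-z_2)(L-z_1)^* + RR^* + \Pi.
$$
Evaluate both sides on the pair $u_1,u_2$. Since $(L-z_i)u_i = -R^*u_i + O(\eta)$, we get
\begin{equation}		\label{eq: commutator}
\langle (L-z_2)^*u_1, (L-z_1)^*u_2 \rangle + \langle \Pi u_1, \Pi u_2 \rangle = O(\eta).
\end{equation}
The same computation with equal indices shows that $(L-z_i)^*u_i$ and $\Pi u_i$ have norms $O(\sqrt{\eta})$.
Therefore
$$
(L-z_2)^*u_1 = (\bar{z}_1-\bar{z}_2)u_1 + O(\sqrt{\eta}), \qquad
(L-z_1)^*u_2 = (\bar{z}_2-\bar{z}_1)u_2 + O(\sqrt{\eta}).
$$
Substituting into \eqref{eq: commutator}, we find that
$$
|z_1-z_2|^2 \, |\langle u_1,u_2 \rangle| \le C \big( \eta + |z_1-z_2|\sqrt{\eta} \big).
$$
So $|\langle u_1,u_2 \rangle| \le 1/8$ if $C_2$ is large enough.

To transfer this to $A$, consider the $3 \times 2$ pencil
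$$
X(u_1,u_2) = \big( (A-z_1)u_1, \; (A-z_2)u_2, \; 4\eta(u_1-u_2) \big),
$$
and let $\tilde{X}$ be the same pencil with $L+R^*$ in place of $A$. Let $\|u_1\|^2 + \|u_2\|^2 = 1$.
Either one of the first two components of $\tilde{X}(u_1,u_2)$ has norm greater than $4\eta$,
or $\|u_1-u_2\|^2 \ge 3/4$ by what we have just proved. Hence $s(\tilde{X})^2 \ge 12\eta^2$,
and Lemma~\ref{lem: comparison} gives $s(X)^2 \ge 11\eta^2$.

Now let $u_1,u_2$ be as in the proposition. Multiplying $u_2$ by a phase, we may assume that
$\langle u_1,u_2 \rangle \ge 0$. Then
$$
22\eta^2 \le \|X(u_1,u_2)\|_2^2 \le 2\eta^2 + 32\eta^2 \big( 1 - \langle u_1,u_2 \rangle \big),
$$
so $\langle u_1,u_2 \rangle \le 3/8$.
\end{proof}

\end{document}
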